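\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\db}{\bar\partial}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\pf}{\noindent{\it Proof.} }
\newcommand{\QED}{\begin{flushright}Q.E.D.\end{flushright}}

\begin{document}

\title{Serre's Question for Threefolds with a Nonconstant Holomorphic Function}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $Y$ be a complex threefold with $H^i(Y,\Omega^j_Y)=0$ for all $i>0$ and $j\geq 0$. We prove that $Y$ is Stein as soon as it has one nonconstant holomorphic function. No algebraic structure, K\"ahler metric, compactification or convexity is assumed. More generally, a complex space of any dimension with this vanishing is Stein if it maps to some $\C^N$ with fibres of dimension at most two. We also construct a singular non-Stein space of dimension four with the Hodge cohomology of a point, and a smooth weakly pseudoconvex non-Stein threefold whose only higher Hodge cohomology is $H^1(Y,\cO_Y)=\C$.
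\end{abstract}

AMS Classification. 32E10, 32C35, 32Q28, 32U40.

\begin{center}
\large 0. Introduction
\end{center}

In 1953 Serre [Se1] asked whether a complex manifold $Y$ must be Stein if
$$H^i(Y,\Omega^j_Y)=0\quad\mbox{for all } i>0 \mbox{ and } j\geq 0. \eqno(*)$$
For curves this is classical. Peternell [P] obtained partial results, in particular for surfaces. For algebraic varieties and algebraic cohomology, Mohan Kumar [Ku] classified the smooth surfaces satisfying $(*)$. Zhang [Z] then studied smooth algebraic threefolds with a nonconstant regular function. She showed that they are fibred over affine curves and that every fibre inherits the vanishing.

Here we return to the question as Serre asked it, with analytic cohomology, and answer it for all threefolds with a nonconstant function.

\medskip
{\bf Theorem A} {\it A connected complex manifold of dimension three is Stein if and only if it satisfies $(*)$ and has a nonconstant holomorphic function.}
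\medskip

The fibres of such a function can be singular, reducible and nonreduced. The proof therefore has to deal with complex spaces, and it gives a statement in every dimension.

\medskip
{\bf Theorem B} {\it Let $Y$ be a complex space with $H^i(Y,\Omega^j_Y)=0$ for $i>0$ and $j=0,1,2$. If there is a holomorphic map $Y\to\C^N$ all of whose fibres have dimension at most two, then $Y$ is Stein.}
\medskip

Taking the map constant, we see that $(*)$ characterizes Stein spaces in dimension two. The next theorem shows that Theorem B is false for fibres of dimension four, and that in dimension three it can fail if a single cohomology class is allowed.

\medskip
{\bf Theorem C} {\it (1) There is a connected smooth threefold $Y$ which has a smooth plurisubharmonic exhaustion function, is not Stein, and satisfies
$$H^0(Y,\cO_Y)=H^1(Y,\cO_Y)=\C,\qquad H^i(Y,\Omega^j_Y)=0\ \mbox{ for all other } (i,j).$$

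(2) There is a connected reduced complex space $Y$ of pure dimension four with $H^0(Y,\cO_Y)=\C$ and $H^i(Y,\Omega^j_Y)=0$ for all $(i,j)\neq(0,0)$. Thus $Y$ satisfies $(*)$ and is not Stein.}
\medskip

The space in (2) is singular. It is an infinite chain of smooth fourfolds, each meeting the next along a surface. We do not decide Serre's question for smooth threefolds on which all holomorphic functions are constant.

The passage from $Y$ to a fibre follows Zhang [Z], and the passage back is a theorem of V\^aj\^aitu [V]. The main work is to produce one nonconstant function on a resolution $M$ of a component of a fibre. Results on the Levi problem such as [E], [MST] and [Sb] start from a plurisubharmonic function or a pseudoconvex boundary, and $M$ is given with neither. We first show that the vanishing of $H^1(M,\Omega^2_M)$ alone forces $M$ to be exhausted by locally Stein open sets. On these sets we prove an inequality of Hodge index type. It shows that the only obstruction to strictly plurisubharmonic functions is a {\it closed} positive current, and the remaining hypotheses exclude such a current. The use of the Hahn--Banach theorem goes back to Harvey and Lawson [HL]. The inequality is modelled on the work of Buchdahl [Bu] and Lamari [L] on compact surfaces. The examples are built from the lattices and units used by Oeljeklaus and Toma [OT].

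Section 1 contains the lemmas on fibres and on locally Stein sets. In Section 2 we construct the function on $M$. Section 3 contains the proofs of Theorems A and B and the two examples.

\medskip
{\bf Convention} Complex spaces are Hausdorff and second countable, and need not be reduced. $\Omega^j_Y$ is the $j$-th exterior power of the sheaf of K\"ahler differentials. Sheaves and cohomology are analytic. We write psh for plurisubharmonic.

\begin{center}
\large 1. Preliminary lemmas
\end{center}

We use the following known results.

\medskip
(F1) (Siu [Si]) Let $S$ be a complex space of dimension at most $d$, where $d\geq1$, and let $F$ be a coherent sheaf. Then $H^i(S,F)=0$ for $i>d$. If $S$ has no compact irreducible component of dimension $d$, then also $H^d(S,F)=0$. In particular, a curve without compact one-dimensional components is Stein.

(F2) (Grauert and Riemenschneider [GR]) If $\mu:M\to S$ is a resolution of a reduced irreducible space of dimension $d\leq2$, then $R^i\mu_*\Omega^d_M=0$ for $i>0$.

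(F3) (Narasimhan [N], Grauert) A complex space is Stein if the normalization of its reduction is Stein.

(F4) (V\^aj\^aitu [V]) If a holomorphic map $X\to\C^N$ has Stein fibres and $H^i(X,\cO_X)=0$ for $1\leq i\leq N$, then the complex space $X$ is Stein.

(F5) (Serre [Se2]) Let $M$ be a manifold of dimension $n$. If $H^q(M,\Omega^n_M)$ and $H^{q+1}(M,\Omega^n_M)$ are Hausdorff, then $H^{n-q}_c(M,\cO_M)$ is the topological dual of $H^q(M,\Omega^n_M)$.

\medskip
The first lemma extends [Z, Theorem 1]. The argument for part (1) of the second is that of Norguet and Siu [NS].

\begin{lemma}
Let $S$ be a fibre of dimension at most two of a holomorphic map $f:Y\to\C^N$, with its natural structure sheaf. If $F$ is coherent and $H^i(Y,F)=0$ for all $i>0$, then $H^i(S,F|_S)=0$ for all $i>0$.
\end{lemma}

\pf We may assume $S=f^{-1}(0)$. Consider the Koszul complex of $F$ and $f_1,\dots,f_N$, placed in degrees $-N,\dots,0$. Its terms are acyclic, so its hypercohomology vanishes in positive degrees. Its cohomology sheaves ${\cal H}^b$ are coherent sheaves on $S$, and ${\cal H}^0=F|_S$. In the spectral sequence $E_2^{a,b}=H^a(S,{\cal H}^b)$, the terms with $b>0$ or $a>2$ are zero. Hence $E_2^{a,0}=E_\infty^{a,0}=0$ for $a\geq1$.
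\QED

\begin{lemma}
Let $S$ be a fibre of the map in Theorem B.

(1) $S$ contains no compact analytic set of positive dimension.

(2) Let $Z$ be the normalization of a two-dimensional irreducible component of $S$, and let $\pi:M\to Z$ be a resolution. Then $H^1(Z,\pi_*\Omega^j_M)=0$ for $j=0,1,2$.
\end{lemma}

\pf Let $S'\subset S$ be reduced and irreducible of dimension $d\geq 1$, and let $\mu:M\to S'$ be a resolution. The pull-back map
$$\Omega^j_Y|_S\longrightarrow\mu_*\Omega^j_M$$
has cokernel supported in dimension less than $d$. Suppose that $H^{d+1}$ vanishes for all coherent sheaves on $S$. By Lemma 1, the image of this map then has zero $H^d$, and hence so does $\mu_*\Omega^j_M$. If $S'$ is compact this is impossible, because (F2) gives $H^d(S,\mu_*\Omega^d_M)=H^d(M,\Omega^d_M)=\C$.

This excludes compact $S'$ of dimension two. By (F1), $H^2$ then vanishes for all coherent sheaves on $S$, which excludes compact curves. So (1) holds.

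In (2), the image of the pull-back map has zero $H^1$ for the same reason. The cokernel is supported on a Stein space, by (1) and (F1). So $H^1(S,\mu_*\Omega^j_M)=0$. This group is $H^1(Z,\pi_*\Omega^j_M)$, since $Z\to S$ is finite.
\QED

An open subset $V$ of a manifold is {\it locally Stein} if its intersection with every coordinate ball is pseudoconvex.

\begin{lemma}
Let $M$ be a connected noncompact smooth surface with $H^1(M,\Omega^2_M)=0$. Then every open set $U\Subset M$ is contained in a locally Stein open set $V\Subset M$.
\end{lemma}

\pf By (F1) and (F5) we have $H^1_c(M,\cO)=0$. The operator $\db$ maps the smooth $(2,0)$-forms onto the $\db$-closed $(2,1)$-forms. By the open mapping theorem there are a compact set $L$ and constants $m,C$ such that every smooth $(2,0)$-form $\xi$ on $M$ satisfies
$$\inf_{s\in H^0(M,\Omega^2)}\ \sup_U|\xi-s|\leq C\|\db\xi\|_{C^m(L)}.$$
We enlarge $L$ so that $U\subset L$ and no component of $M-L$ is relatively compact.

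Let $\mu$ be a smooth $(0,2)$-form with compact support in $U$ whose class in $H^2_c(M,\cO)$ is zero. It annihilates the holomorphic $2$-forms on $M$, so $|\int\mu\wedge\xi|\leq C'\|\db\xi\|_{C^m(L)}$. By the Hahn--Banach theorem,
$$\mu=\db\nu\quad\mbox{for a current $\nu$ supported in $L$.}\eqno(1)$$

Call an open set $V'$ {\it admissible} if $U\subset V'\subset L$ and the map $H^2_c(U,\cO)\to H^2_c(V',\cO)$ is surjective. The set $U$ is admissible. By a partition of unity, any union of admissible sets is admissible. Let $V$ be the largest admissible set.

Let $\Delta$ be the unit disc. Consider an open holomorphic embedding of $\Delta^2$ in $M$, with coordinates $z_1,z_2$, such that
$$H=\{r<|z_1|<1\}\times\Delta\subset V$$
for some $r<1$. We shall show that $\Delta^2\subset V$. By the characterization of pseudoconvexity through Hartogs figures ([FG], Chapter II), this proves the lemma.

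First we show $\Delta^2\subset L$. Suppose that $x=(x_1,x_2)\in\Delta^2-L$. Then $|x_1|\leq r$. Take $\chi\in C_c^\infty(\Delta)$ equal to $1$ near $\{|z_1|\leq r\}$, and consider the compactly supported $(0,1)$-current
$$\alpha=\chi(z_1)\,\db\frac{1}{z_2-x_2}.$$
The current $\db\alpha$ has compact support in $V$. Since $V$ is admissible, $\db\alpha=\mu+\db\nu'$, where $\mu$ is smooth with compact support in $U$ and $\nu'$ has compact support in $V$. The class of $\mu$ in $H^2_c(M,\cO)$ is zero, so (1) applies. Since $H^1_c(M,\cO)=0$, we obtain
$$\alpha-\nu'-\nu=\db g$$
for a distribution $g$ with compact support.

Let $O$ be the component of $M-L$ containing $x$. The set $D=O\cap(\Delta\times\{x_2\})$ lies in $\{|z_1|\leq r\}$, so it is a closed analytic curve in $O$. The function $g$ is holomorphic on the connected set $O-D$. It vanishes on a nonempty open subset, because $O$ is not relatively compact. Hence $g=0$ on $O-D$. But $g-1/(z_2-x_2)$ is holomorphic near $x$, a contradiction.

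By the maximum principle, restriction embeds $H^0(\Delta^2,\Omega^2)$ topologically in $H^0(H,\Omega^2)$. By (F5) and the Hahn--Banach theorem, $H^2_c(H,\cO)\to H^2_c(\Delta^2,\cO)$ is surjective. Therefore $V\cup\Delta^2$ is admissible, and $\Delta^2\subset V$.
\QED

The next two lemmas are standard (for the first, compare [E]). We include the short proofs.

\begin{lemma}
Let $\beta$ be a Hermitian form on a connected noncompact manifold $M$, and let $V\Subset M$ be locally Stein. There is a smooth exhaustion function $u\geq1$ on $V$ such that $u$ and $u'=u-\log u$ satisfy
$$\beta+\ddb u\geq0,\qquad \beta+\ddb u'\geq u^{-2}\,i\partial u\wedge\db u.\eqno(2)$$
\end{lemma}

\pf Choose finitely many coordinate balls $B'_k\Subset B''_k\Subset B_k$ such that the $B'_k$ cover $\bar V$. Let $\delta_k$ be the Euclidean distance to the boundary of $V\cap B_k$. The function $-\log\delta_k$ is psh, and on $V\cap B''_k$ it differs from $-\log{\rm dist}(\cdot,\partial V)$ by a bounded function. Take smooth functions $\tau_k\leq0$ which vanish on $B'_k$ and are sufficiently negative near $\partial B''_k$. Then
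$$u_0(x)=\max\{\tau_k(x)-\log\delta_k(x):\ x\in B''_k\}$$
is a continuous exhaustion function with $\ddb u_0\geq-C\beta$. Smooth it by Richberg's theorem ([D2], I.5), multiply by a small constant and add a constant. This gives the first inequality. The second follows from
$\ddb u'=(1-u^{-1})\,\ddb u+u^{-2}\,i\partial u\wedge\db u$.
\QED

\begin{lemma}
A connected noncompact smooth surface $M$ has a Hermitian form $\beta$ with $\partial\db\beta=0$.
\end{lemma}

\pf Fix a Hermitian form $\beta_0$. The elliptic operator $Pg=\ddb g\wedge\beta_0/\beta_0^2$ has no term of order zero, and its adjoint is $P^*g=\ddb(g\beta_0)/\beta_0^2$. Exhaust $M$ by connected smoothly bounded domains $M_k\Subset M_{k+1}$. By the maximum principle, the Dirichlet problem for $-P$ on $M_k$ has a positive solution operator, and hence so does that for $-P^*$. Solve $-P^*g_k=h_k$ with zero boundary values, where $h_k\geq0$ is nonzero and compactly supported in $M_k-\bar M_{k-1}$. Then $g_k>0$ in $M_k$. Normalize the $g_k$ at a fixed point. By Harnack's inequality, a subsequence converges to a positive solution of $P^*g=0$. Put $\beta=g\beta_0$.
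\QED

\begin{center}
\large 2. Construction of a nonconstant function on a fibre
\end{center}

In this section we work under the following assumption, which Lemma 2 provides.

\medskip
{\bf (H)} $Z$ is a connected noncompact normal surface, $\pi:M\to Z$ is a resolution which is an isomorphism over the regular part, and $H^1(Z,\pi_*\Omega^j_M)=0$ for $j=0,1,2$.
\medskip

The singular points of $Z$ form a discrete set, possibly infinite. Fix $\beta$ as in Lemma 5. For each irreducible exceptional curve $E$, let $\theta_E$ be a curvature form of $\cO(E)$ supported in a small neighbourhood of $E$, normalized to represent the first Chern class. For a closed $(1,1)$-current $T$ with compact support, put $T\cdot E=\int T\wedge\theta_E$. This number does not depend on the choice of $\theta_E$.

\begin{lemma}
(1) $H^1(M,\Omega^2_M)=0$, and $H^1(M,\cO_M)$ is Hausdorff.

(2) Let $T$ be a closed positive $(1,1)$-current with compact support on $M$. If $T\cdot E=0$ for every exceptional curve $E$, then $T=0$.
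\end{lemma}

\pf By (H), (F1) and the Leray spectral sequence, restriction gives isomorphisms
$$H^1(M,\Omega^j_M)\cong\prod_{s\in{\rm Sing}\,Z}H^1(N_s,\Omega^j_M),\qquad j=0,1,2.\eqno(3)$$
Here $N_s$ is the inverse image of any small Stein neighbourhood of $s$, and the factors are the stalks of $R^1\pi_*\Omega^j_M$. For $j=2$ they vanish by (F2). For $j=0$ they are finite dimensional, hence Hausdorff. This proves (1).

The $(2,1)$-form $\partial\beta$ is $\db$-closed, so $\partial\beta=\db\rho$ for a $(2,0)$-form $\rho$. Since $H^2(M,\cO)=0$, conjugation gives $\rho=\partial\eta$ for a $(1,0)$-form $\eta$. Then $\beta+\db\eta+\partial\bar\eta$ is a closed real $(1,1)$-form. The intersection matrix of each $\pi^{-1}(s)$ is negative definite. So there are real numbers $c_E$ such that
$$\theta=\beta+\db\eta+\partial\bar\eta-\sum_Ec_E\theta_E$$
has integral zero on every exceptional curve. The sum is locally finite.

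The form $\theta$ is exact near each $\pi^{-1}(s)$. There we can write $\theta=\partial a_s+\db\bar a_s$, with $a_s$ a $\db$-closed $(0,1)$-form. By (3) with $j=0$, there is a $\db$-closed $(0,1)$-form $a$ on $M$ with $a=a_s+\db g_s$ near each $\pi^{-1}(s)$. The form $\theta-\partial a$ is $\db$-closed on $M$, and it equals $\db(\bar a_s+\partial g_s)$ near $\pi^{-1}(s)$. By (3) with $j=1$, it is $\db$-exact on $M$.

Thus $\beta-\sum c_E\theta_E$ is the sum of a $\partial$-exact form and a $\db$-exact form. Hence $\int T\wedge\beta=\sum c_E\,T\cdot E=0$, and so $T=0$.
\QED

\begin{lemma}
On every open set $W\Subset M$ there is a psh function $w\in L^1_{\rm loc}(W)$ with $\ddb w\geq\beta$.
\end{lemma}

\pf Let ${\cal C}$ be the convex set of smooth semipositive $(1,1)$-forms $\gamma$ with compact support in $W$ and $\int\gamma\wedge\beta=1$. Put
$$e(\gamma)=\sup|\ddb\gamma/\beta^2|.$$
Suppose that $e$ has a positive lower bound on ${\cal C}$. The Hahn--Banach theorem then gives a real distribution $w$ of order zero with $\langle w,\ddb\gamma\rangle\geq1$ for all $\gamma\in{\cal C}$. This says exactly that $\ddb w\geq\beta$. So it is enough to bound $e$ from below.

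\smallskip
{\it Step 1. A metric.} By Lemmas 3 and 6 there is a locally Stein $V\Subset M$ which contains $\bar W$ and the finitely many exceptional curves meeting $\bar W$. Take $u,u'$ as in Lemma 4, and put
$$\omega=3\beta+\ddb(u+u')\quad\mbox{on } V.$$
Then $\partial\db\omega=0$, and (2) gives
$$\omega\geq\beta,\qquad-\omega\leq\ddb u\leq\omega,\qquad i\partial u\wedge\db u\leq u^2\omega.\eqno(4)$$
For a real function $g$, write ${\cal D}(g)=\int i\partial g\wedge\db g\wedge\omega$. Let $R$ be a large regular value of $u$, and let $V_R=\{u<R\}$. If $g$ is smooth on $\bar V_R$ and zero on the boundary, then $\int_{V_R}\ddb(g^2)\wedge\omega=0$. Therefore
$${\cal D}(g)=-\int g\,\ddb g\wedge\omega=-\int g\,\ddb(g\omega),\qquad\int g^2\beta^2\leq C\,{\cal D}(g).\eqno(5)$$
The last inequality follows from $\omega\geq\beta$ and the Poincar\'e inequality on a fixed relatively compact domain of $M$ containing $\bar V$. Its constant does not depend on $R$.

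\smallskip
{\it Step 2. A potential.} We claim that there is a constant $C_0$ with the following property. For every $\gamma\in{\cal C}$ there is a smooth function $v\geq0$ on $V$ such that
$$(\gamma+\ddb v)\wedge\omega=0,\qquad{\cal D}(v)<\infty,\qquad\int_Wv\,\beta^2\leq C_0.\eqno(6)$$
Fix $h\in C_c^\infty(V)$ with $h\geq0$ and $h=1$ on $W$. On $V_R$ solve
$$\ddb v_R\wedge\omega=-\gamma\wedge\omega,\qquad\ddb(g_R\,\omega)=-h\beta^2,$$
with zero boundary values. Both problems are uniquely solvable by (5), and $v_R\geq0$ by the maximum principle. By (5) and the Cauchy--Schwarz inequality, the energies and the $L^2(\beta^2)$ norms of $v_R$ and $g_R$ are bounded independently of $R$.

Interior elliptic estimates now bound $g_R$ on $\bar W$, uniformly in $R$. The function $g_R$ does not depend on $\gamma$, and $\omega$ is comparable to $\beta$ on $\bar W$. Hence
$$\int_Wv_R\,\beta^2\leq\int v_R\,h\beta^2=\int g_R\,\gamma\wedge\omega\leq C_0,$$
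with $C_0$ independent of $R$ and $\gamma$. By the same interior estimates, a subsequence of the $v_R$ converges in $C^\infty_{\rm loc}(V)$. Its limit satisfies (6).

\smallskip
{\it Step 3. The index inequality.} Put $\tilde\gamma=\gamma+\ddb v$. Since $\tilde\gamma\wedge\omega=0$, we have $\tilde\gamma^2=-|\tilde\gamma|^2_\omega\,dV_\omega$ at every point. Let $\chi$ be a smooth function on $\R$ with values in $[0,1]$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put $\chi_R=\chi(u/R)$. The form $\ddb\chi_R$ is supported in $\{R\leq u\leq2R\}$, and by (4) it lies between $-C\omega$ and $C\omega$, with $C$ independent of $R$. Since ${\cal D}(v)$ is finite,
$$\int\chi_R(\ddb v)^2=-\int\ddb\chi_R\wedge i\partial v\wedge\db v\longrightarrow0\qquad(R\to\infty).$$
For large $R$ we have $\chi_R=1$ on $W$. Also $\gamma^2\geq0$. Consequently
$$\int\chi_R\tilde\gamma^2=\int\gamma^2+2\int v\,\ddb\gamma+\int\chi_R(\ddb v)^2\geq-2C_0\,e(\gamma)+o(1).$$
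Letting $R\to\infty$, we obtain
$$\int_V|\gamma+\ddb v|^2_\omega\,dV_\omega\leq2C_0\,e(\gamma).\eqno(7)$$

\smallskip
{\it Step 4. Conclusion.} Suppose that $\gamma_k\in{\cal C}$ and $e(\gamma_k)\to0$. Let $v_k$ be the corresponding potentials. A subsequence of the $\gamma_k$ converges to a positive current $T$ supported in $\bar W$, with $\int T\wedge\beta=1$. By (7), $T=-\lim\ddb v_k$ as currents on $V$. So $T$ is closed, and it annihilates every closed $(1,1)$-form with compact support in $V$. An exceptional curve $E$ either lies in $V$ or is disjoint from $\bar W$. In both cases $T\cdot E=0$. This contradicts Lemma 6.
\QED

We need two theorems of Demailly.

\medskip
(F6) ([D1], Proposition 3.7) Suppose that $\ddb w\geq\beta$ near a compact set. Then near that set there is another function with this property which is smooth outside a nowhere dense analytic set $A$ and tends to $-\infty$ along $A$. (The approximation loses a small multiple of $\beta$, which is recovered by rescaling. Its proof uses only a finite covering by coordinate balls, so it applies near a compact subset of any manifold.)

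(F7) ([D2], Theorem VIII.6.1) Let $X$ be an $n$-dimensional manifold with a complete K\"ahler metric, and let $F$ be a Hermitian line bundle with positive curvature. Then every smooth, compactly supported, $\db$-closed $F$-valued $(n,1)$-form is $\db$ of a square integrable $F$-valued $(n,0)$-form.

\begin{theorem}
Under the assumption (H), there is a nonconstant holomorphic function on $Z$.
\end{theorem}

\pf Suppose not. Since $Z$ is normal, $H^0(M,\cO)=\C$. By Lemma 6, the operator $\db$ on smooth functions has closed range. Fix a coordinate ball $B\Subset M$. The open mapping theorem gives a compact set $L\supset B$ and constants $m,C$ with
$$\inf_{c\in\C}\ \sup_B|g-c|\leq C\|\db g\|_{C^m(L)}\qquad\mbox{for all } g\in C^\infty(M).$$
So every function holomorphic near $L$ is constant on $B$. We shall construct one which is not.

Choose a locally Stein $V\Subset M$ containing $L$, and take $u,u'$ as in Lemma 4. By Lemma 7 and (F6), there is a function $w$ near $\bar V$ with $\ddb w\geq\beta$, smooth outside an analytic set $A$ and tending to $-\infty$ along $A$. Choose distinct points $a,b\in B-A$. For $x=a,b$, let $\ell_x$ be a function which is smooth on $M-\{x\}$ and equals $4\log|z-x|$ near $x$. Fix a smooth metric on $K_M^{-1}$, with curvature form $\Theta$. For suitable large constants $C_1,C_2$, the function
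$$\psi=C_1w+\ell_a+\ell_b-C_2$$
satisfies $\psi\leq-1$, $\ddb\psi\geq\beta$ and $\Theta+\ddb\psi\geq\beta$ on $V$.

Put $V^*=V-(A\cup\{a,b\})$. On $V^*$ we have, by (2),
$$\ddb\bigl(2\psi-\log(-\psi)+u'\bigr)\geq\beta+\psi^{-2}\,i\partial\psi\wedge\db\psi+u^{-2}\,i\partial u\wedge\db u.$$
The left side is a K\"ahler metric in which the exhaustion function $\log(-\psi)+\log u$ of $V^*$ has bounded gradient. So this metric is complete.

Let $\chi$ be a smooth function with compact support in $B-(A\cup\{b\})$, equal to $1$ near $a$. Regard $\db\chi$ as a $(2,1)$-form with values in $K_M^{-1}$, and multiply the metric of this bundle by $e^{-\psi}$. By (F7), there is a function $g$ on $V^*$ with
$$\db g=\db\chi,\qquad\int_{V^*}|g|^2e^{-\psi}\beta^2<\infty.$$
The function $\chi-g$ is holomorphic on $V^*$ and square integrable, so it extends holomorphically to $V$. Since $e^{-\psi}$ is integrable neither near $a$ nor near $b$, the extension equals $1$ at $a$ and $0$ at $b$. This is the required contradiction.
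\QED

\begin{center}
\large 3. Structure of $Y$ with and without nonconstant functions
\end{center}

\noindent{\it Proof of Theorem B.} Let $S$ be a fibre, and let $Z$ be the normalization of a two-dimensional component of $S$. By Lemma 2, $Z$ satisfies (H) and contains no compact curve. Theorem 1 gives a nonconstant function $Z\to\C$. Its fibres are Stein by (F1). Since $H^1(Z,\cO_Z)=0$, the surface $Z$ is Stein by (F4).

The other components of the normalization of $S$ are points and noncompact Riemann surfaces, again by Lemma 2. So $S$ is Stein by (F3). All fibres of $Y\to\C^N$ are therefore Stein, and (F4) shows that $Y$ is Stein.
\QED

\noindent{\it Proof of Theorem A.} The fibres of a nonconstant function have dimension at most two, so Theorem B applies. The converse follows from Cartan's Theorem B.
\QED

{\bf Remark 1} Let $Y$ be a connected smooth threefold satisfying $(*)$. Then $Y$ is also Stein if $H^1(Y,\Z)\neq0$, or if some nonzero effective divisor has torsion class in $H^2(Y,\Z)$. Indeed, since $H^1(Y,\cO_Y)=0$, the exponential sequence produces a nonconstant function in both cases.

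\medskip
We turn to the examples. Let $\epsilon$ be an algebraic unit with $s\geq 1$ real conjugates $\epsilon_1,\dots,\epsilon_s$ and exactly one pair $\tau,\bar\tau$ of nonreal conjugates. Put $K={\mathbb Q}(\epsilon)$. The embeddings $\epsilon\mapsto\epsilon_k$ and $\epsilon\mapsto\tau$ make $\Lambda=\Z[\epsilon]$ a lattice in $\R^s\times\C$. Write $(z_1,\dots,z_s,t)$ for the coordinates of $\C^s\times\C$, and put $y={\rm Im}\,z$. For a convex open set $I\subset\R^s$, let
$$G_I=\{(z,t):\ y\in I\}/\Lambda.$$
Fix a surjective homomorphism $\ell:\Lambda\to\Z$. For $\kappa\in\C^*$, let $L_\kappa$ be the flat line bundle on $G_I$ whose sections are the functions with $g(x+\lambda)=\kappa^{\ell(\lambda)}g(x)$. Part (1) of the next lemma is known; see Otiman and Toma [OtT].

\begin{lemma}
(1) The Dolbeault cohomology of $G_I$ is the exterior algebra on $dz_1,\dots,dz_s,dt,d\bar t$.

(2) If $\kappa\neq1$ is algebraic, then $H^i(G_I,L_\kappa)=0$ for all $i\geq0$.
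\end{lemma}

\pf The manifold $G_I$ is the product of $I$ and the real torus $(\R^s\times\C)/\Lambda$. Extend each $m\in{\rm Hom}(\Lambda,\Z)$ to a real linear form on $\R^s\times\C$. Put $c=\log\kappa/2\pi i$, with $c=0$ when $\kappa=1$. The coefficients of an $L_\kappa$-valued form have Fourier expansions
$$\sum_m g_m(y)\,e^{2\pi i(m+c\ell)}.$$
If $\iota$ is contraction with $\partial/\partial\bar t$, then $\db\iota+\iota\db=\partial/\partial\bar t$. This operator multiplies the term of index $m$ by
$$\delta_m=2\pi i\,b_m+b_\ell\log\kappa,\qquad b_m=\partial m/\partial\bar t.$$
We can write $m(\lambda)={\rm Tr}(\mu\lambda)$, with $\mu\in K$ of bounded denominator. Then $b_m$ is the image of $\mu$ under the embedding $\epsilon\mapsto\bar\tau$. So $m\mapsto b_m$ is injective, and $b_m$ is algebraic, of height bounded by a polynomial in $|m|$.

Let $\kappa=1$. For $m\neq0$, taking the norm of $\mu$ gives $|\delta_m|\geq(2+|m|)^{-C}$. Division by $\delta_m$ therefore preserves smoothness, and the subcomplex of forms without constant Fourier term is exact. The complementary subcomplex is isomorphic to the de Rham complex of $I$ tensored with the exterior algebra on $dz_k,dt,d\bar t$. This proves (1).

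Let $\kappa\neq1$ be algebraic. If $\delta_m=0$, then $c$ is algebraic, hence rational by the Gelfond--Schneider theorem. It follows that $m=-c\ell$. As $\ell$ is surjective, $c$ is an integer, contrary to $\kappa\neq1$. Thus $\delta_m$ is a nonzero linear form in the two fixed logarithms $2\pi i$ and $\log\kappa$, with algebraic coefficients of bounded degree. By Baker's theorem ([B], Theorem 3.1), such a form is bounded below by a fixed negative power of the height of its coefficients. So $|\delta_m|\geq(2+|m|)^{-C}$ for all $m$, and the whole complex is exact.
\QED

\noindent{\it Proof of Theorem C(1).} Let $\epsilon$ be a root of $x^4-x^3-3x^2-1$. This polynomial has no rational root and reduces to $(x+1)(x^3+x+1)$ modulo $2$, so it is irreducible. By Descartes' rule it has exactly two real roots, and they satisfy
$$2<\epsilon_1<3,\qquad-2<\epsilon_2<-1.$$
No product of a nonempty set of roots equals $1$. Indeed, the product of all four is $-1$, and no root is $\pm1$; this deals with one, three or four roots. For two roots, we have $\epsilon_1\epsilon_2<0$ and $\tau\bar\tau<1$, while the other products are not real.

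Take $I=\{y_1>0\}\subset\R^2$. The map $(z_1,z_2,t)\mapsto(\epsilon_1z_1,\epsilon_2z_2,\tau t)$ induces an automorphism $\phi$ of $G_I$. It multiplies $y_1$ by $\epsilon_1$, so it generates a free and properly discontinuous action of $\Z$. Let $Y=G_I/\Z$. The long exact sequence of this cyclic covering is
$$\cdots\to H^i(Y,\Omega^j)\to H^i(G_I,\Omega^j)\stackrel{\phi^*-1}{\longrightarrow}H^i(G_I,\Omega^j)\to H^{i+1}(Y,\Omega^j)\to\cdots.$$
By Lemma 8, the eigenvalues of $\phi^*$ are the products of sets of roots. So $\phi^*-1$ is invertible except on the constants. This gives the stated cohomology.

The lines $z={\rm const}$ map to nonconstant entire curves with relatively compact image, so $Y$ is not Stein.

Finally, put $a=\log|\epsilon_2|/\log\epsilon_1$, so that $0<a<1$. Choose an even integer $p$ with $p(1-a)\geq1$. The function $y_2^{\,p}\,y_1^{-pa}$ is $\phi$-invariant and defines a smooth exhaustion of $Y$. It is convex on $I$, because $p\geq pa+1$. Hence it is psh.
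\QED

\noindent{\it Proof of Theorem C(2).} Let $\epsilon$ be a root of $x^3-x+1$. Then $s=1$, $\epsilon_1<-1$ and $\epsilon_1\tau\bar\tau=-1$. We need two facts about these numbers.

\smallskip
(i) No product of a nonempty subset of $\{\epsilon_1,\tau,\bar\tau\}$ equals $1$.

(ii) $\epsilon_1^a\tau^b\neq1$ for integers $a,b\geq0$ which are not both zero.
\smallskip

The first is clear. If the second failed, some positive power of $\tau$ would be real. It would then be rational, since the cubic field ${\mathbb Q}(\tau)$ is not real. Being a unit, it would be $\pm1$. But $|\tau|<1$.

Write $G$, $G^+$, $G^-$ for $G_I$ with $I=\R$, $(0,\infty)$, $(-\infty,0)$. The unit $\epsilon$ acts on $G$ by $(z,t)\mapsto(\epsilon_1z,\tau t)$.

\smallskip
{\it Step 1. One component.} Let
$$f:\ \hat P=(\C^2\times G)/\Lambda\longrightarrow G,\qquad\lambda\cdot(x,x')=(x+\lambda,\ \epsilon^{\ell(\lambda)}x').$$
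This is a flat bundle with fibre $G$. We use primes for the fibre coordinates. Put
$$U_1=\{y<0\},\qquad U_2=\{y'\neq0\},\qquad P=U_1\cup U_2\subset\hat P.$$
Then $P$ is a connected manifold of dimension four. We claim that
$$f^*:H^i(G,\Omega^j)\longrightarrow H^i(P,\Omega^j)\quad\mbox{is bijective for all } i,j.\eqno(8)$$

The sets $U_1$, $U_2$, $U_1\cap U_2$ are flat bundles over $G^-$, $G$, $G^-$, with fibres $G$, $G^+\sqcup G^-$, $G^+\sqcup G^-$ respectively. The fibres have finite dimensional cohomology by Lemma 8(1). By the K\"unneth formula, the sheaves $R^qf_*\Omega^j$ are in each case direct sums of bundles $L_\kappa$ with $\kappa$ algebraic.

By Lemma 8, each such $L_\kappa$ has the same cohomology on $G$ as on $G^-$. The Leray spectral sequence shows that restriction from $U_2$ to $U_1\cap U_2$ is bijective on cohomology. By the Mayer--Vietoris sequence, so is restriction from $P$ to $U_1$.

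For $U_1$, fact (i) shows that every summand involving $dz'$, $dt'$ or $d\bar t'$ has $\kappa\neq1$, and hence has no cohomology. The only remaining summand is $\Omega^j_{G^-}\subset f_*\Omega^j$. This proves (8).

Let $A$ be the intersection of $P$ with the zero section of $\hat P$. Then $f$ maps $A$ isomorphically onto $G^-$. Let $F$ be the component $\{y'>0\}$ of the fibre of $P$ over a point with $y>0$. Then $F\cong G^+\cong G^-$. The surfaces $A$ and $F$ are closed in $P$ and disjoint. By (8), for $(i,j)\neq(0,0)$,
$$H^i(P,\Omega^j_P)\to H^i(A,\Omega^j_A)\ \mbox{is bijective},\qquad H^i(P,\Omega^j_P)\to H^i(F,\Omega^j_F)\ \mbox{is zero}.\eqno(9)$$

\smallskip
{\it Step 2. The chain.} Take copies $(P_k,A_k,F_k)$ for $k\geq1$. Let $Y$ be obtained by identifying $A_k$ with $F_{k+1}$ for every $k$. A function on $Y$ is holomorphic when its restriction to each $P_k$ is holomorphic. Put
$$Q=(\C^2\times0)\cup(0\times\C^2)\subset\C^4.$$
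Near $A_k$, the space $Y$ is isomorphic to a neighbourhood of the zero section in a flat bundle over $G^-$ with fibre $Q$. The monodromy of $\lambda$ is ${\rm diag}(\epsilon_1,\tau)^{\ell(\lambda)}$ on the first plane and the identity on the second. Thus $Y$ is a connected reduced complex space of pure dimension four.

The local product structure gives an exact sequence
$$0\longrightarrow{\cal T}^j\longrightarrow\Omega^j_Y\longrightarrow\bigoplus_k\Omega^j_{P_k}\longrightarrow\bigoplus_k\Omega^j_{A_k}\longrightarrow0.\eqno(10)$$
To describe ${\cal T}^j$, let $T^b$ be the kernel of the restriction of $\Omega^b_Q$ to the two planes. It is finite dimensional and supported at the origin. Along $A_k$, the sheaf ${\cal T}^j$ is the direct sum over $b$ of the tensor products of $\Omega^{j-b}_{A_k}$ with the flat bundle with fibre $T^b$.

The space $T^b$ is spanned by eigenvectors of the diagonal torus of $\C^4$. A form of weight zero in the first two coordinates is pulled back from the second plane, so it lies in $T^b$ only if it is zero. By (ii), the monodromy therefore has no eigenvalue $1$ on $T^b$. So ${\cal T}^j$ is, along each $A_k$, a sum of bundles $L_\kappa$ with $\kappa\neq1$ algebraic. By Lemma 8(2) it has no cohomology in any degree.

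Now (10) gives a long exact sequence
$$\cdots\to H^i(Y,\Omega^j_Y)\to\prod_kH^i(P_k,\Omega^j)\stackrel{\delta}{\longrightarrow}\prod_kH^i(A_k,\Omega^j)\to H^{i+1}(Y,\Omega^j_Y)\to\cdots,$$
where $\delta(c)_k=c_k|_{A_k}-c_{k+1}|_{F_{k+1}}$. For $(i,j)\neq(0,0)$, the map $\delta$ is bijective by (9). For $(i,j)=(0,0)$, all the factors are $\C$ and $\delta(c)_k=c_k-c_{k+1}$. This map is surjective with kernel $\C$. Hence $H^0(Y,\cO_Y)=\C$ and all other Hodge cohomology groups of $Y$ vanish. Having positive dimension and no nonconstant functions, $Y$ is not Stein.
\QED

{\bf Remark 2} In Theorem C(1), the groups $H^i(Y,\Omega^j_Y)$ vanish for all $i\geq0$ when $j\geq1$. So any positive answer to Serre's question in the remaining three-dimensional case must use the hypothesis $H^1(Y,\cO_Y)=0$, even if $Y$ is weakly pseudoconvex.

\end{document}
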